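\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{question}[lem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ro}{\mathring R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\title{A family of positively curved steady Ricci solitons without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

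\begin{abstract}
The flying wings of Lai and their K\"ahler analogs show that a steady Ricci soliton of positive sectional curvature need not be rotationally symmetric. All of these examples, however, retain a continuous symmetry, and in dimension three and in the K\"ahler setting such a symmetry is unavoidable. We show that in general no symmetry is forced: $\R^{12}$ carries a $16$-parameter family of complete steady gradient Ricci solitons with positive sectional curvature and trivial isometry group. They are $\kappa$-noncollapsed, have linear curvature decay, and can be taken arbitrarily close to the Bryant soliton on compact sets. In every dimension $4k+4\geq16$ the same construction gives examples whose isometry group is $\Sp(1)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
A \emph{steady gradient Ricci soliton} is a complete Riemannian manifold $(M,g)$ together with a function $f$ such that
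\begin{equation}\label{soliton}
\Ric=\nabla^2f .
\end{equation}
It generates a Ricci flow that exists for all time and moves only by diffeomorphisms. Such flows model Type II singularities. The basic examples are Hamilton's cigar, the Bryant soliton on $\R^n$ \cite{Bryant}, and Cao's K\"ahler soliton on $\mathbb C^n$ \cite{Cao}. Each has positive sectional curvature and is rotationally symmetric, and much of the subject has been concerned with how far the first property implies the second.

There are strong results in the positive direction. Brendle proved that a non-flat $\kappa$-noncollapsed steady soliton of dimension three is the Bryant soliton \cite{Br13}. He reached the same conclusion in higher dimensions for solitons of positive sectional curvature asymptotic to a round cylinder \cite{Br14}. Deng--Zhu \cite{DZ} proved rotational symmetry for noncollapsed solitons with nonnegative curvature operator and linear curvature decay. In the K\"ahler case, Cao \cite{Cao} conjectured that positive curvature implies $U(n)$-symmetry.

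Full rotational symmetry is now known to fail. Lai \cite{Lai24} constructed the $\mathbb Z_2\times O(n-1)$-invariant flying wings, and further families are due to Chan--Lai--Lee \cite{CLL} and Lavoyer--Peachey \cite{LP}. Cao's conjecture was disproved by Apostolov--Cifarelli \cite{ApCi} for $n=2$, and in all higher dimensions by the K\"ahler flying wings of Chan--Conlon--Lai \cite{CCL}.

Each of these examples keeps a continuous symmetry, and in several settings this is a theorem. In dimension three, positive curvature forces $O(2)$-symmetry \cite{Lai25}. A K\"ahler soliton always has the Killing field $J\nabla f$, and in complex dimension two positive curvature forces a two-torus of isometries \cite{Zhang}. In real dimension four, a noncollapsed soliton of positive sectional curvature is the Bryant soliton or one of Lai's examples \cite{Deng}. What remains of the symmetry problem is therefore the following.

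\begin{question}\label{Q}
Does a steady gradient Ricci soliton with positive sectional curvature always have a nontrivial isometry? Does it always have a Killing field?
\end{question}

\subsection{Main results}

\subsubsection{Solitons without symmetry}
We answer both parts in the negative.

\begin{mtheorem}\label{thmA}
There is a $16$-parameter family of pairwise non-homothetic complete steady gradient Ricci solitons on $\R^{12}$ with positive sectional curvature and trivial isometry group. They are $\kappa$-noncollapsed and their curvature decays linearly. The family can be chosen inside any $C^\infty_{\rm loc}$-neighborhood of the Bryant soliton.
\end{mtheorem}

To our knowledge these are the first positively curved steady solitons without a Killing field. They show that the theorem of Deng--Zhu loses all of its symmetry conclusion when the curvature operator is replaced by the sectional curvature. The same happens to the theorem in \cite{Br14} when the cross-section of the cylinder is allowed to be a non-round Einstein sphere.

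\subsubsection{Families with prescribed isometry groups}
Theorem \ref{thmA} comes from a family in which we can compute every isometry group. Let $k\ge2$ and $n=4k+4$. The group $G=\Sp(k+1)\cdot\Sp(1)\subset O(n)$ acts on $\R^n=\HH^{k+1}$ by $x\mapsto Qxq^{-1}$. It acts by conjugation through $\Sp(k+1)$ on the space $\fp$ of traceless quaternionic Hermitian matrices of size $k+1$. Set
\[
\cK=\cK_1\oplus\cK_2\oplus\cK_3,\qquad \cK_1=\cK_2=\fp,\qquad
\cK_3=\begin{cases}\HH^3,&k=2,\\0,&k\ge3.\end{cases}
\]

\begin{mtheorem}\label{thmB}
There are a $G$-invariant neighborhood of $0$ in $\cK$ and a smooth family $(\R^n,g_v,f_v)$ of complete steady gradient Ricci solitons, parametrized by this neighborhood, with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $g_v$ has positive sectional curvature and is $\kappa$-noncollapsed. Its scalar curvature has maximum $1$ and is comparable to $(1+\operatorname{dist}(0,\cdot))^{-1}$.
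\item $g_v$ and $g_w$ are homothetic if and only if $w\in G\cdot v$.
\item The full isometry group of $g_v$ is the stabilizer $G_v$.
\end{enumerate}
The family can be chosen inside any $C^\infty_{\rm loc}$-neighborhood of the Bryant soliton.
\end{mtheorem}

\begin{mcor}\label{corC}
For every $k\geq3$, the space $\R^{4k+4}$ carries a $(2k+3)(k-1)$-parameter family of pairwise non-homothetic $\kappa$-noncollapsed steady gradient Ricci solitons with positive sectional curvature and isometry group $\Sp(1)$.
\end{mcor}

We obtain the trivial group only in dimension $12$. The reason is the inequality $10k+9<8k+16-\frac{12}{2k+3}$ in Proposition \ref{modes}, which holds for $k=2$ and fails for $k\ge3$. Our examples do not have nonnegative curvature operator, by \cite{DZ}, and we do not settle Question \ref{Q} under that stronger condition.

\subsection{Outline of proofs}
The flying wings of \cite{Lai24,CCL} are limits of expanding solitons, and their positivity comes from a curvature condition preserved by the Ricci flow. Positive sectional curvature is not preserved, so we combine two other methods.

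\smallskip
\noindent\textbf{ODE methods:} Besides the round metric, $S^{4k+3}$ carries Jensen's Einstein metric \cite{Jensen}. An ancient Ricci flow joins it to the round one \cite{BKN}. Chi \cite{Chi} found $G$-invariant steady solitons asymptotic to a paraboloid over the Jensen sphere, and we claim no novelty for these symmetric solitons. We need a uniform lower bound on their sectional curvature, so we give an independent construction of those near the Bryant soliton.

\smallskip
\noindent\textbf{Deformation methods:} The Jensen metric is unstable under the Ricci flow. Unstable directions of a shrinking soliton give rise to ancient flows; see \cite{Li} for a general theory. We show that here they give deformations of the steady soliton which decay at spatial infinity. The analytic framework follows Deruelle's work on expanders \cite{Der}. We also use the Ricci tensor as a barrier, an idea of Anderson--Chow \cite{AC} that Brendle \cite{Br13,Br14} applied to steady solitons.

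\smallskip
Section \ref{sec2} contains preliminaries, and Section \ref{sec3} constructs the symmetric soliton. In Section \ref{sec4} we find enough unstable directions of the Jensen metric to break the symmetry. Section \ref{sec5} treats the linearized soliton equation. In Section \ref{sec6} we solve the nonlinear equation, show that the solutions are gradient and positively curved, and compute their isometry groups. Appendix \ref{app} contains a curvature computation.

\section{Preliminaries}\label{sec2}

\subsection{Steady solitons}
Our convention is that $\Rm(A,B,A,B)$ is the sectional curvature for orthonormal $A,B$. We write $(\Ro h)_{ij}=R_{ikjl}h_{kl}$. On a soliton \eqref{soliton} put $X=\nabla f$, $\Delta_f=\Delta+\nabla_X$ and
\[
Lh=\Delta_fh+2\Ro h
\]
for symmetric $2$-tensors $h$. The standard identities are
\begin{equation}\label{ids}
\Delta_ff=R+|X|^2=\text{const},\qquad \nabla R=-2\Ric(X),\qquad L\Ric=0 .
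\end{equation}
Commuting derivatives in \eqref{soliton} and then using \eqref{ids} gives
\begin{equation}\label{harnack}
\begin{aligned}
\Rm(A,B,C,X)&=(\nabla_A\Ric)(B,C)-(\nabla_B\Ric)(A,C),\\
\Rm(B,X,B,X)&=\big(\Delta\Ric-\tfrac12\nabla^2R+2\Ro\Ric-\Ric^2\big)(B,B).
\end{aligned}
\end{equation}
The right-hand sides are the tensors in Hamilton's Harnack quadratic \cite{Ham}. What matters for us is that they do not involve $X$.

For a metric $\tilde g=g+h$, let $W(h)^l=\tilde g^{ij}(\tilde\Gamma^l_{ij}-\Gamma^l_{ij})$ be the DeTurck vector field, and set
\begin{equation}\label{Phi}
\Phi(h)=-2\Ric(\tilde g)+\cL_{X+W(h)}\tilde g .
\end{equation}
This is a quasilinear elliptic operator with $\Phi(0)=0$, and its linearization at $0$ is $L$. A zero of $\Phi$ is a steady soliton with vector field $X+W(h)$, which is not a priori a gradient.

\subsection{Squashed spheres}
Let $N=n-1=4k+3$. Write the round metric of $S^N$ as $g_\cV+g_\cH$, where $\cV$ and $\cH$ are the vertical and horizontal distributions of the Hopf fibration $S^N\to\HH P^k$. Up to scale, the $G$-invariant metrics on $S^N$ are
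\[
\gamma_t=t\,g_\cV+g_\cH .
\]
The base has sectional curvature in $[1,4]$ and Einstein constant $4k+8$, and the fibers are totally geodesic. Let $U_1,U_2,U_3$ be the $\gamma_t$-unit generators of the $\Sp(1)$-action, and let $I_1,I_2,I_3$ be the corresponding complex structures on $\cH$. For basic horizontal fields $Y,Y'$, O'Neill's formulas \cite[Chapter 9]{Besse} give
\begin{equation}\label{oneill}
\nabla_YU_i=\nabla_{U_i}Y=\sqrt t\,I_iY,\qquad K(U_i,Y)=t,\qquad
K(Y,Y')=K_{\HH P^k}(Y,Y')-3t\sum_i\langle I_iY,Y'\rangle^2 ,
\end{equation}
where $K$ is the sectional curvature of an orthonormal pair. The Ricci eigenvalues of $\gamma_t$ on $\cV$ and $\cH$ are
\[
p(t)=\frac2t+4kt,\qquad q(t)=4k+8-6t .
\]
Their difference is
\[
d(t):=p(t)-q(t)=\frac2t\,(1-t)\Big(1-\frac t{t_*}\Big),\qquad t_*=\frac1{2k+3}.
\]
The \emph{Jensen metric} is $\gamma_*=\gamma_{t_*}$. Its Einstein constant is $\Lambda=4k+8-6t_*$.

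\begin{lem}\label{stab}
If $t\neq1$, the stabilizer of $\gamma_t$ in $O(n)$ is $G$.
\end{lem}

\begin{proof}
An element of the stabilizer preserves $\cV$, so it permutes the quaternionic lines in $\HH^{k+1}$. The real-linear maps that send each such line to itself are exactly the right multiplications by quaternions. Hence the element normalizes $\Sp(1)$. All automorphisms of $\Sp(1)$ are inner and its centralizer is $\Sp(k+1)$, so the element lies in $G$.
\end{proof}

\subsection{Doubly warped products}
In geodesic polar coordinates, a $G$-invariant metric on a ball in $\R^n$ has the form
\begin{equation}\label{dwp}
g=dr^2+a(r)^2g_\cV+b(r)^2g_\cH .
\end{equation}
We write $\Sigma_r$ for the orbit at distance $r$, and set
\[
\nu=\partial_r,\qquad t=a^2/b^2,\qquad \alpha=a'/a,\qquad \beta=b'/b .
\]
Let $A=s\nu+U+Y$ and $B=s'\nu+U'+Y'$, with $U,U'\in\cV$ and $Y,Y'\in\cH$. The components of $A\wedge B$ are
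\[
w_1=sU'-s'U,\quad w_2=U\times U',\quad w_3=sY'-s'Y,\quad w_4=U\otimes Y'-U'\otimes Y,\quad w_5=Y\wedge Y' .
\]
We also put $\omega=\sum_i\langle I_iY,Y'\rangle U_i$, with the $U_i$ of unit length. Note that $w_1\perp w_2$ and $|\omega|\le|w_5|$.

\begin{lem}\label{curv}
Where $t<1$, and for a suitable choice of the signs of $w_2$ and $\omega$,
\[
\Rm(A,B,A,B)=\sum_{j=1}^5K_j|w_j|^2+\frac{3(1-t)}{b^2}|\omega|^2+6\langle m_1w_1+m_2w_2,\omega\rangle ,
\]
where
\begin{gather*}
K_1=-\frac{a''}a,\quad K_2=\frac1{a^2}-\alpha^2,\quad K_3=-\frac{b''}b,\quad K_4=\frac t{b^2}-\alpha\beta,\quad K_5=\frac1{b^2}-\beta^2,\\
m_1=\frac{\sqrt t}{b}(\beta-\alpha),\qquad m_2=\frac{1-t}{b^2}.
\end{gather*}
\end{lem}

The proof is in Appendix \ref{app}.

\section{Symmetric solitons of positive curvature}\label{sec3}

\begin{prop}\label{sym}
Every $C^\infty_{\rm loc}$-neighborhood of the Bryant soliton with $R(0)=1$ contains a complete $G$-invariant steady gradient soliton $(\R^n,g,f)$, with $R(0)=1$ and $f(0)=0$, that has the following properties.
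\begin{enumerate}[label=\textnormal{(\alph*)}]
\item The sectional curvature is positive. If $r$ is large, $s\in\R$, and $e_1\perp e_2$ are tangent to $\Sigma_r$ with $|e_2|=1$, then
\[
\Rm(sX+e_1,e_2,sX+e_1,e_2)\ge c\,(s^2r^{-2}+|e_1|^2r^{-1}).
\]
\item There is $\eta\in(0,\frac12]$ such that, as $r\to\infty$,
\[
t=t_*+O(r^{-\eta}),\qquad b^2=2\Lambda r\,(1+O(r^{-\eta})),\qquad \alpha,\ \beta,\ f'-1=O(r^{-1}).
\]
\item With $T=f+4$, we have $|\nabla^j\Rm|\le C_jT^{-1-j/2}$ for all $j$, and $\pm\nabla_X\Ric\le CT^{-1}\Ric$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the solution near the origin.}
On a small ball about the tip of the Bryant soliton, the Dirichlet problem for $L$ is invertible. The implicit function theorem gives, for small $\varepsilon>0$, a solution of $\Phi(h)=0$ with boundary value $-\varepsilon b^2g_\cV$. It is $G$-invariant by uniqueness, it is smooth, and it tends smoothly to $0$ as $\varepsilon\to0$. A $G$-invariant vector field is radial, hence a gradient. So we have a gradient soliton of the form \eqref{dwp} on the ball, with $t<1$ on the boundary. We rescale it so that $R+|X|^2=1$.

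With $\xi=f'+3\alpha+4k\beta$, the soliton equation reads
\begin{equation}\label{ode}
\alpha'=-\xi\alpha+\frac{p(t)}{b^2},\qquad \beta'=-\xi\beta+\frac{q(t)}{b^2},\qquad \xi'=-3\alpha^2-4k\beta^2 .
\end{equation}
The condition $R+|X|^2=1$ is the first integral
\begin{equation}\label{integral}
\xi^2=1+b^{-2}(3p+4kq)+3\alpha^2+4k\beta^2 .
\end{equation}
We continue the solution by \eqref{ode}. The function $u=\log(b/a)$ vanishes at the origin and satisfies
\[
(e^fa^3b^{4k}u')'=-e^fa^3b^{4k-2}d(t).
\]
For $t>t_*$ the right-hand side has the sign of $u$. Thus $u\ge0$ on the ball by the maximum principle. Beyond the ball, $t$ is then less than $1$ and strictly decreasing for as long as $t>t_*$.

\emph{Step 2: the solution for large $r$.}
Put $y=b^{-2}$, $P=\alpha b^2$ and $Q=\beta b^2$. Then
\begin{gather*}
P'=-\xi P+p(t)+2PQy,\qquad Q'=-\xi Q+q(t)+2Q^2y,\\
t'=2t(P-Q)y,\qquad y'=-2Qy^2 .
\end{gather*}
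Let $E=(P-p(t),\,Q-q(t))$, and consider the region
\[
\mathcal D=\{t_*/2\le t\le1,\ |E|\le1,\ 0<y\le y_0\}.
\]
The constant $y_0$ will be small, and constants in $O(\cdot)$ depend only on $k$. In $\mathcal D$, the function $1/y$ grows at a rate bounded above and below. By \eqref{integral},
\[
E'=-E+yH(t,y,E)
\]
with $H$ smooth up to $y=0$. Differentiating gives $E''=-E'+O(y^2)+O(y|E'|)$. So if the solution lies in $\mathcal D$ at $r_1$, the bound $|E|\le1$ is preserved, and while it stays in $\mathcal D$,
\[
|E|\le Ce^{-(r-r_1)}+Cy,\qquad |E'|\le Ce^{-(r-r_1)/2}+Cy^2 .
\]

On the Bryant soliton, $t=1$, $y\to0$ and $P=Q=bb'\to4k+2$. Fix $r_1$ so large that $y\le y_0/2$ and $|E|\le\frac12$ there. We can then fix $r_2>r_1$, independent of small $\varepsilon$, such that
\begin{equation}\label{slow}
E=O(y),\qquad E',E''=O(y^2),\qquad t'=2ty\,(d(t)+O(y))\qquad\text{for }r\ge r_2 .
\end{equation}
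For small $\varepsilon$, the solution is close to the Bryant soliton on $\{r\le r_2\}$, so it has positive sectional curvature there.

The function $d$ is negative on $(t_*,1)$, positive on $(0,t_*)$, and has a simple zero at $t_*$. If $t$ ever reaches $t_*$, then by \eqref{slow} it stays within $O(y_0)$ of $t_*$. Until then it decreases, by Step 1. So the solution never leaves $\mathcal D$, it exists for all $r$, and $t_*-O(y_0)\le t<1$. Since $\int y\,dr=\infty$, equation \eqref{slow} forces $t\to t_*$, at a rate $O(r^{-\eta})$ for some $\eta>0$. As $(b^2)'=2Q$ and $f'=\xi-3\alpha-4k\beta$, this proves (b).

\emph{Step 3: positivity.}
Let $r\ge r_2$. We have $K_1=-P'y+(2PQ-P^2)y^2$, and \eqref{slow} gives $P'=2tp'(t)d\,y+O(y^2)$. The same computation applies to $K_3$. Up to a factor $1+O(y)$ in the $K_j$, and up to an error $O(y^{5/2})$ in $m_1$, the coefficients in Lemma \ref{curv} are
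\begin{gather*}
K_1=(p^2-16kt\,d)\,y^2,\quad K_3=(q^2+12t\,d)\,y^2,\quad K_2=y/t,\quad K_4=ty,\quad K_5=y,\\
m_1=-\sqrt t\,d\,y^{3/2},\qquad m_2=(1-t)y .
\end{gather*}
On $[t_*,1]$ we have $d\le0$, and we claim that
\begin{equation}\label{three}
12t|d|<q^2,\qquad 9t(1-t)^2<4-3t,\qquad 9t\,d^2<(p^2+16kt|d|)(4-3t).
\end{equation}
We use $|d|\le(4k+6)(1-t)$, $t(1-t)\le\frac14$ and $4-3t\ge4(1-t)$. The first inequality follows from $12t|d|\le6(2k+3)<(4k+2)^2\le q^2$. The second follows from $9t(1-t)^2\le\frac94(1-t)$. For the third, $k\ge2$ gives
\[
9|d|\le(36k+54)(1-t)\le64k(1-t)\le16k(4-3t).
\]

Set $K_\omega=K_5+3(1-t)y=(4-3t)y+O(y^2)$. The inequalities \eqref{three} are strict on a compact interval. So for $y_0$ small there is $c_0>0$ such that
\[
K_1,K_3\ge c_0y^2,\qquad 9m_j^2\le(1-c_0)^2K_jK_\omega\quad(j=1,2).
\]
Since $w_1\perp w_2$,
\[
6|\langle m_1w_1+m_2w_2,\omega\rangle|\le(1-c_0)\big(K_1|w_1|^2+K_2|w_2|^2+K_\omega|\omega|^2\big).
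\]
Moreover $K_\omega|\omega|^2\le K_5|w_5|^2+3(1-t)y|\omega|^2$. Lemma \ref{curv} therefore gives $\Rm(A,B,A,B)\ge c_0\sum_jK_j|w_j|^2$, which proves (a).

The same formulas give $|\Rm|\le C/T$. Shi's estimates for the Ricci flow generated by the soliton give the derivative bounds in (c). Finally, $\Ric$ is diagonal in a radially parallel frame. Its entries are $3K_1+4kK_3\ge cy^2$ and $f'\alpha,\,f'\beta\ge cy$. By \eqref{slow}, their radial derivatives are $O(y^3)$ and $O(y^2)$ respectively. This proves the last claim in (c).
\end{proof}

\section{Unstable directions of the Jensen sphere}\label{sec4}

On $(S^N,\gamma_*)$ let $\Delta_L=\nabla^*\nabla+2\Lambda-2\Ro$ be the Lichnerowicz Laplacian. An eigentensor with eigenvalue below $2\Lambda$ is an unstable direction for the Ricci flow. This criterion, and the conformal directions used below, go back to \cite{CHI}; see \cite{NS} for related spectral computations on $S^7$. If $h$ has eigenvalues $h_i$ in an orthonormal eigenbasis $e_i$, then
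\begin{equation}\label{weitz}
\langle2\Lambda h-2\Ro h,h\rangle=\sum_{i,j}K(e_i,e_j)(h_i-h_j)^2 .
\end{equation}

For $A\in\fp$, let $\varphi_A(x)=\langle Ax,x\rangle$. This descends to an eigenfunction on $\HH P^k$ with eigenvalue $\lambda=8k+8$. Its Hessian there is $2\langle A\,\cdot,\cdot\rangle-2\varphi_Ag_\cH$. Let $S_A$ be the pullback to $S^N$ of the traceless part of this Hessian. It is horizontal and commutes with each $I_i$. Finally put
\[
\theta=4kt\,g_\cV-3g_\cH,\qquad c_k=4k-2-\tfrac2k>0,\qquad \tau_A=c_k\varphi_A\theta-3S_A .
\]

\begin{lem}\label{TT}
For every $t$, the tensor $\tau_A$ is traceless and divergence-free for $\gamma_t$. For $t=t_*$ and $A\ne0$,
\[
0<\int\langle\Delta_L\tau_A,\tau_A\rangle<2\Lambda\int|\tau_A|^2 .
\]
\end{lem}

\begin{proof}
We drop the subscript $A$. By \eqref{oneill}, $\nabla_{U_i}\theta=0$ and $\nabla_{U_i}S=0$; the second identity uses $[S,I_i]=0$. For horizontal $Y,Y'$, the mixed components of the derivatives are
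\begin{equation}\label{mixed}
(\nabla_Y\theta)(U_i,Y')=N\sqrt t\,\langle I_iY,Y'\rangle,\qquad (\nabla_YS)(U_i,Y')=-\sqrt t\,S(I_iY,Y').
\end{equation}
All other components of $\nabla\theta$ vanish, and the remaining components of $\nabla S$ are those computed on $\HH P^k$. Hence $\operatorname{div}(\varphi\theta)=-3\,d\varphi$. Commuting derivatives on $\HH P^k$ gives
\[
\operatorname{div}S=\big(4k+8-\lambda+\tfrac\lambda{4k}\big)d\varphi=-c_k\,d\varphi .
\]
This proves the first claim, and it also shows that $S\not\equiv0$.

Now let $t=t_*$. We have $|\theta|^2=12kN$, and \eqref{mixed} gives $|\nabla\theta|^2=24ktN^2$. The sum \eqref{weitz} for $\theta$ is also $24ktN^2$. So the Rayleigh quotient of $\varphi\theta$ equals
\[
\lambda+4tN=8k+16-12t=2\Lambda .
\]

On an Einstein manifold the Lichnerowicz Laplacian commutes with taking Hessians and traces. So $S$ has Rayleigh quotient $\lambda$ on $\HH P^k$. On $S^N$, the components \eqref{mixed} add $6t|S|^2$ to $|\nabla S|^2$, and the planes spanned by a vertical and a horizontal vector add $6t|S|^2$ to \eqref{weitz}. The correction term in $K(Y,Y')$ contributes nothing, because the eigenspaces of $S$ are invariant under the $I_i$. So the Rayleigh quotient of $S$ is $\lambda+12t$. This is less than $2\Lambda=\lambda+8-12t$, since $t_*<\frac13$.

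The cross terms $\langle\varphi\theta,S\rangle$, $\langle\nabla(\varphi\theta),\nabla S\rangle$ and $\langle\Ro(\varphi\theta),S\rangle$ are pointwise multiples of $\operatorname{tr}S$ and its derivatives, so they vanish. The Rayleigh quotient of $\tau$ is thus a strict convex combination of $2\Lambda$ and $\lambda+12t$.
\end{proof}

\begin{prop}\label{modes}
There are numbers $\mu_j\in(0,2\Lambda)$ and a $G$-equivariant linear map $v\mapsto e_v$ from $\cK$ to symmetric $2$-tensors on $S^N$ such that $\Delta_Le_v=\mu_je_v$ for $v\in\cK_j$.

Furthermore, for each $t$ there is a linear map $\mathcal F_t$ on symmetric $2$-tensors which vanishes on all Lie derivatives of $\gamma_t$, depends continuously on $t$, and is such that $v\mapsto\mathcal F_{t_*}(e_v)$ is injective.
\end{prop}

\begin{proof}
For $A\in\cK_1$ take $e_A=\varphi_A\gamma_*$, so that $\mu_1=8k+8<2\Lambda$.

The operator $\Delta_L$ commutes with $G$ and preserves traceless divergence-free tensors. By Lemma \ref{TT}, the projection of $\tau_B$ to some eigenspace with eigenvalue $\mu_2<2\Lambda$ is nonzero for some $B$. Since $\fp$ is irreducible, it is nonzero for all $B\ne0$. We take this projection as $e_B$ for $B\in\cK_2$. The metric $\gamma_*$ has positive sectional curvature, by Lemma \ref{curv} with $a,b$ constant and the second inequality in \eqref{three}. So \eqref{weitz} gives $\mu_2>0$.

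A linear function $\ell_w=\langle w,\cdot\rangle$ has eigenvalue $4k$ for the horizontal part of the round Laplacian and $3$ for the vertical part. Its eigenvalue on $\gamma_*$ is therefore $4k+3/t_*=10k+9$. For $k=2$ this is
\[
29<\tfrac{212}7=2\Lambda .
\]
We take $e_w=\ell_w\gamma_*$ for $w\in\cK_3$.

Let $\mathcal F_t(e)$ consist of two pieces: the linearization of the scalar curvature at $\gamma_t$ in the direction $e$, and the functional $B\mapsto\int\langle e,\tau_B\rangle$ computed with $\gamma_t$. Both vanish on Lie derivatives, because $\gamma_t$ has constant scalar curvature and $\tau_B$ is divergence-free.

Suppose that $\mathcal F_{t_*}(e_v)=0$ for $v=(A,B,w)$. The linearized scalar curvature vanishes on $e_B$. On $\psi\gamma_*$, where $\psi$ is an eigenfunction with eigenvalue $\mu\ge8k+8$, it equals $((N-1)\mu-N\Lambda)\psi$, and this coefficient is positive. So $A=0$ and $w=0$. Then $\int|e_B|^2=\int\langle e_B,\tau_B\rangle=0$, which gives $B=0$.
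\end{proof}

We set $\sigma_j=1-\mu_j/(2\Lambda)\in(0,1)$. These will be the decay rates of the deformations.

\section{The linearized soliton equation}\label{sec5}

From now on $(\R^n,g,f)$ is a fixed soliton from Proposition \ref{sym}. Outside a compact set it is uniformly equivalent to $dr^2+r\gamma_1$, and it has bounded geometry at scale $\sqrt T$. For $\delta>0$, let $C^{l,1/2}_\delta$ be the space of symmetric $2$-tensors with finite norm
\[
\sum_{j\le l}\sup T^{\delta+j/2}|\nabla^jh|+\sup T^{\delta+l/2+1/4}[\nabla^lh]_{1/2}.
\]
Here the H\"older seminorm is taken on balls whose radius is a small fixed multiple of $\sqrt T$. Set
\[
\cX=\{h\in C^{4,1/2}_\delta:\ \nabla_Xh\in C^{2,1/2}_{\delta+1}\},\qquad \cY=C^{2,1/2}_{\delta+1},
\]
and give $\cX$ the graph norm. The operator $\Phi$ is a smooth $G$-equivariant map from a neighborhood of $0$ in $\cX$ to $\cY$. Indeed, the only term containing $X$ and $h$ is the linear term $\cL_Xh$, and the remaining terms scale like curvature.

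Along each radial geodesic, the frame made of $\nu$ and unit vertical and horizontal vectors is parallel. We use it to regard a tensor on $\R^n\setminus\{0\}$ as a curve $h(r)$ of sections of $\operatorname{Sym}^2(\R\oplus TS^N)$ over $(S^N,\gamma_*)$.

\begin{prop}\label{linear}
For a suitable $\delta\in(0,\frac12)$, the operator $L:\cX\to\cY$ is surjective and has finite-dimensional kernel. There is a $G$-equivariant linear map $v\mapsto h_v$ from $\cK$ to $\ker L$ such that, for $v\in\cK_j$,
\[
h_v(r)=r^{-\sigma_j}(e_v+o(1)),\qquad |\nabla h_v|=O(r^{-\sigma_j-1/2}).
\]
\end{prop}

We begin with two lemmas.

\begin{lem}\label{schauder}
Let $\sigma>0$ and $Lh=F\in C^{2,1/2}_{\sigma+1}$. Suppose that the average of $|h|^2$ over each orbit is at most $CT^{-2\sigma}$. Then $h\in C^{4,1/2}_\sigma$ and $\nabla_Xh\in C^{2,1/2}_{\sigma+1}$.
\end{lem}

\begin{proof}
Let $\phi_s$ be the flow of $X$. Then $\phi_{-s}^*g$ is a Ricci flow, and $\phi_{-s}^*h$ solves the Lichnerowicz heat equation along it with source $-\phi_{-s}^*F$. Given a point $x$, restrict to a ball about $x$ of radius comparable to $\sqrt{T(x)}$ and to times $s\in[-T(x),0]$. Then rescale by $T(x)^{-1}$.

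By Proposition \ref{sym}, we obtain a parabolic system with scalar principal part and uniformly smooth coefficients. The hypothesis bounds the $L^2$ norm of the solution, hence its supremum on a smaller cylinder. The interior Schauder estimate for sources that are H\"older in space and bounded in time \cite{Brandt} then bounds the spatial $C^{4,1/2}$ norm. The bound on $\nabla_Xh$ follows from the equation.
\end{proof}

\begin{lem}\label{barrier}
The Dirichlet problem for $L$ is uniquely solvable on every ball $\{r\le\rho\}$. If $F\in\cY$ has compact support, then $Lh=F$ has a global solution with $|h|\le C/T$.
\end{lem}

\begin{proof}
Let $\vartheta>0$ be an integrable function on $[0,\infty)$, and put $\mathcal B=\big(1+\int_f^\infty\vartheta\big)\Ric$. By \eqref{ids},
\[
L\mathcal B=-(\vartheta+\vartheta'|X|^2)\Ric-2\vartheta\,\nabla_X\Ric .
\]
Choose $f_0$ so that $\pm\nabla_X\Ric\le\frac18\Ric$ where $f\ge f_0$. Where $f\le f_0$ we have $\pm\nabla_X\Ric\le C_0|X|\Ric$ for some $C_0$. Take $\vartheta'=2C_0^2\vartheta$ on $[0,f_0]$ and $\vartheta'\ge-\vartheta/2$ beyond it. Then $\mathcal B>0$, $L\mathcal B<0$ and $|\mathcal B|\le C/T$.

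Suppose that $Lh=F$ on a ball, that $h=0$ on its boundary, and that $\pm F\le-mL\mathcal B$ for some $m\geq0$. We claim that $\pm h\le m\mathcal B$. Otherwise, for some $m'>m$ and some choice of sign, the tensor $Z=m'\mathcal B\mp h$ is nonnegative and has a null vector $e$ at an interior point. There $(\Delta_fZ)(e,e)\ge0$. Also $(\Ro Z)(e,e)\ge0$, because the sectional curvature is nonnegative. This contradicts $LZ<0$ and proves the claim.

With $m=0$ we get uniqueness, and existence follows from the Fredholm alternative. For compactly supported $F$ we can choose $m$ independently of the ball, and then let $\rho\to\infty$ along a subsequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Let $Y_1,Y_2,\dots$ be an orthonormal basis of the Lie algebra of $G$, viewed as Killing fields. For a large number $M$, let $\Pi$ be the projection onto the representations of $G$ with Casimir eigenvalue at most $M$. We take $M$ large enough to include those in $\cK$. The projection is given by averaging against a smooth function on $G$. So it is bounded on our spaces and commutes with $L$.

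\emph{High modes.} Suppose that $\Pi h=0$. Then $\sum_i\int|\cL_{Y_i}h|^2\ge M\int|h|^2$ on each orbit. On the other hand, $|\cL_{Y_i}h|\le C(\sqrt T|\nabla h|+|h|)$. Let $u$ be the average of $|h|^2$ over the orbits. Since $|\Rm|\le C/T$, for $M$ large the equation $Lh=F$ implies
\[
\tfrac12\Delta_fu\ge T^{-1}u-\|F\|_\cY\,T^{-1-\delta}\sqrt u .
\]
Moreover $\Delta_fT^{-2\delta}\le0$ for $\delta<\frac12$. Hence $u-\|F\|_\cY^2T^{-2\delta}$ has no positive interior maximum.

If $\Pi F=0$, this gives a uniform bound for the solutions of the Dirichlet problems in Lemma \ref{barrier}. A subsequence converges, and the limit lies in $\cX$ by Lemma \ref{schauder}. The same argument with $F=0$ shows that $\ker L$ lies in the image of $\Pi$.

\emph{Low modes.} If $\Pi h=h$, then $h(r)$ takes values in a fixed finite-dimensional space $\mathcal E$ of sections. The equation $Lh=F$ becomes an ordinary differential equation,
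\begin{equation}\label{low}
h''+\xi h'-\mathbb A(r)h=F .
\end{equation}
In particular $\ker L$ is finite-dimensional. The operator $\mathbb A(r)$ consists of the derivatives along $\Sigma_r$ and the curvature term. By Proposition \ref{sym}(b), $\xi=1+O(r^{-1})$, and the metric $b^{-2}g$ near $\Sigma_r$ approaches the cylinder over $\gamma_*$. Thus
\[
\mathbb A(r)=r^{-1}\mathbb A+O(r^{-1-\eta}),\qquad \mathbb A=\tfrac1{2\Lambda}(\nabla^*\nabla-2\Ro),
\]
where $\mathbb A$ is computed on translation-invariant tensors on that cylinder. It is symmetric on $\mathcal E$, and $\mathbb Ae_v=-\sigma_je_v$ for $v\in\cK_j$.

We claim that if $\sigma>0$ and $-\sigma$ is not an eigenvalue of $\mathbb A$ on $\mathcal E$, then for $F=O(r^{-1-\sigma})$, equation \eqref{low} has a solution $h=O(r^{-\sigma})$ on $[r_0,\infty)$ with $r_0$ large. In the variables $w=h'$ and $z=h+h'$, the equation reads
\[
z'=r^{-1}\mathbb Az+F+F_1,\qquad w'=-w+r^{-1}\mathbb Az+F+F_1 ,
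\]
where $F_1$ is linear in $(z,w)$ and $|F_1|\le C(r^{-1}|w|+r^{-1-\eta}|z|)$.

First omit $F_1$. On each eigenspace of $\mathbb A$, solve for $z$ by integrating from $r_0$ if the eigenvalue is below $-\sigma$, and from $\infty$ otherwise. Then solve for $w$ by integrating from $r_0$. This gives
\[
\sup\big(r^\sigma|z|+r^{1+\sigma}|w|\big)\le C\sup r^{1+\sigma}|F| ,
\]
with $C$ independent of $r_0$. In these norms $F_1$ is an operator of size $O(r_0^{-\eta})$. A Neumann series now proves the claim.

Choose $\delta<\min\{\frac12,\sigma_1,\sigma_2,\sigma_3\}$, omitting $\sigma_3$ if $k\ge3$, such that $-\delta$ is not an eigenvalue of $\mathbb A$ on $\mathcal E$. Given $F=\Pi F\in\cY$, apply the claim with $\sigma=\delta$ and cut off the solution near $r_0$. The remaining error has compact support, so Lemma \ref{barrier} removes it. Together with Lemma \ref{schauder} and the high modes, this proves surjectivity.

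Finally let $v\in\cK_j$. Then $L(r^{-\sigma_j}e_v)=O(r^{-1-\sigma_j-\eta})$. Apply the claim to this error, with an admissible $\sigma$ between $\sigma_j$ and $\min\{\sigma_j+\eta,1\}$. Cutting off and using Lemma \ref{barrier} as before gives $h_v=r^{-\sigma_j}e_v+O(r^{-\sigma})$ with $Lh_v=0$. We choose $h_v$ linearly in $v$ and average over $G$ to make it equivariant. Lemma \ref{schauder} gives the derivative bound and shows that $h_v\in\cX$.
\end{proof}

\section{Construction of the steady Ricci solitons}\label{sec6}

The kernel of $L$ has a closed $G$-invariant complement in $\cX$, namely its orthogonal complement for the $L^2$ product on a large ball. By Proposition \ref{linear} and the implicit function theorem, there is a smooth $G$-equivariant map $v\mapsto h(v)\in\cX$, defined near $0\in\cK$, with
\[
\Phi(h(v))=0,\qquad h(0)=0,\qquad Dh|_0(v)=h_v .
\]
Put $g_v=g+h(v)$ and $X_v=X+W(h(v))$. By elliptic regularity, these are smooth and depend smoothly on $v$ in $C^\infty_{\rm loc}$. The metric $g_v$ is uniformly equivalent to $g$, hence complete, and
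\begin{equation}\label{nongrad}
2\Ric(g_v)=\cL_{X_v}g_v .
\end{equation}

\subsection{The potential and the curvature}

\begin{lem}\label{gradient}
For small $v$, we have $X_v=\nabla^{g_v}f_v$ for a smooth function $f_v$.
\end{lem}

\begin{proof}
In this proof all operators refer to $g_v$. Let $\Delta_H=-(dd^*+d^*d)$ and $\mathcal M=\Delta_H+\cL_{X_v}$. The divergence and the trace of \eqref{nongrad} give $\Delta X_v=-\Ric(X_v)$. Also $\cL_{X_v}X_v^\flat=2\Ric(X_v,\cdot)$. Hence $\mathcal MX_v^\flat=0$. For any $1$-form $\zeta$, the Ricci terms cancel by \eqref{nongrad}, and we get
\[
\langle\mathcal M\zeta,\zeta\rangle=\tfrac12(\Delta+X_v)|\zeta|^2-|\nabla\zeta|^2 .
\]

Solve $\partial_sF_s=(\Delta+X_v)F_s$ with $F_0=f$. The geometry, the drift and $(\Delta+X_v)f$ are all bounded. So there is a solution for which $F_s-f$ and $dF_s$ are bounded on finite time intervals. Since $\mathcal M$ commutes with $d$, the form $\zeta_s=X_v^\flat-dF_s$ satisfies $\partial_s\zeta_s=\mathcal M\zeta_s$. Therefore
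\[
(\partial_s-\Delta-X_v)|\zeta_s|^2\le0,\qquad |\zeta_0|^2\le CT^{-2\delta}.
\]

We have $(\Delta+X_v)T=1+O(|v|)$, $|\nabla T|^2\le1+O(|v|)$, $T\ge4$ and $\delta<\frac12$. It follows that $(T+s/4)^{-2\delta}$ is a supersolution for small $v$. By the maximum principle, $\zeta_s\to0$ uniformly as $s\to\infty$. So $X_v^\flat$ is a uniform limit of exact forms. It is therefore closed, and hence exact.
\end{proof}

\begin{lem}\label{positive}
For small $v$, the metric $g_v$ has positive sectional curvature.
\end{lem}

\begin{proof}
On a fixed compact set this holds by continuity. Outside it, $X_v$ is transverse to $\Sigma_r$. So every $2$-plane is spanned by vectors $sX_v+e_1$ and $e_2$, with $e_1,e_2$ as in Proposition \ref{sym}(a).

The direct estimate $|\Rm_{g_v}-\Rm_g|\le C|v|T^{-1}$ is too weak for planes containing the radial direction. However, $g_v$ is a gradient soliton by Lemma \ref{gradient}, so \eqref{harnack} applies to both metrics. Since $h(v)$ is small in $C^{4,1/2}_\delta$, we get
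\begin{align*}
|\Rm_{g_v}(\cdot,\cdot,\cdot,X_v)-\Rm_g(\cdot,\cdot,\cdot,X)|&\le C|v|\,T^{-3/2},\\
|\Rm_{g_v}(\cdot,X_v,\cdot,X_v)-\Rm_g(\cdot,X,\cdot,X)|&\le C|v|\,T^{-2}.
\end{align*}
Hence $\Rm_{g_v}(sX_v+e_1,e_2,sX_v+e_1,e_2)$ differs from the corresponding quantity for $g$ and $X$ by at most
\[
C|v|\big(|s|T^{-1}+|e_1|T^{-1/2}\big)^2 .
\]
For small $v$, this is absorbed by the lower bound in Proposition \ref{sym}(a).
\end{proof}

In particular $f_v$ is strictly convex. Since $0$ is a nondegenerate zero of $X$, the function $f_v$ has a unique critical point $o_v$, which depends smoothly on $v$. We normalize $f_v(o_v)=0$. The constant $R+|X_v|^2$ equals $1$, as one sees at infinity. So $o_v$ is the unique maximum point of the scalar curvature, and $R(o_v)=1$.

\subsection{Isometries}
We now attach to each $g_v$ a metric on $S^N$ which is canonical up to $O(n)$. Fix a large radius $\rho$. Let $\iota_v=g_v(o_v)^{-1/2}$, an isometry from Euclidean $\R^n$ to $(T_{o_v}\R^n,g_v)$. For $u\in S^N$, let $x_v(u)$ be the point where the $g_v$-geodesic ray from $o_v$ with velocity $\iota_vu$ meets the level set $\{f_v=f(\rho)\}$. Define
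\[
\Theta(v)=b(\rho)^{-2}\,x_v^*g_v .
\]
For small $v$, the map $\Theta$ is smooth and $G$-equivariant. We have $\Theta(0)=\gamma_{t(\rho)}$, and $t(\rho)\ne1$.

\begin{lem}\label{transverse}
If $\rho$ is large and $v\neq0$, then $D\Theta|_0(v)$ is not a Lie derivative of $\Theta(0)$.
\end{lem}

\begin{proof}
Let $v\in\cK_j$, and use dots for derivatives at $0$ in the direction $v$. Write $\dot x=\dot x^\top+\chi\nu$ along $\Sigma_\rho$, and let $\mathrm{II}$ be the second fundamental form of $\Sigma_\rho$. The tangential part $\dot x^\top$ contributes a Lie derivative. So modulo Lie derivatives of $\Theta(0)$,
\begin{equation}\label{DTheta}
D\Theta|_0(v)\equiv b(\rho)^{-2}\big(h_v|_{T\Sigma_\rho}+2\chi\,\mathrm{II}\big),\qquad \chi=-\dot f/f'(\rho).
\end{equation}

Differentiating $df_v=g_v(X_v,\cdot)$ gives $d\dot f=h_v(X,\cdot)+\dot W^\flat=O(r^{-\sigma_j})$. The function $\dot f$ has mean zero on $\Sigma_\rho$, because it depends equivariantly on $v$ and $\cK$ has no trivial summand. The diameter of $\Sigma_\rho$ is $O(\rho^{1/2})$, so $\chi=O(\rho^{1/2-\sigma_j})$. Since $|\mathrm{II}|=O(\rho^{-1})$, the right-hand side of \eqref{DTheta} equals $\rho^{-\sigma_j}(e_v+o(1))$ as $\rho\to\infty$.

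By equivariance, that right-hand side lies in a fixed finite-dimensional space of tensors. So the convergence is smooth, and
\[
\rho^{\sigma_j}\,\mathcal F_{t(\rho)}\big(D\Theta|_0(v)\big)\longrightarrow\mathcal F_{t_*}(e_v)\qquad\text{for }v\in\cK_j .
\]
The limiting map is injective on $\cK$ by Proposition \ref{modes}. Hence $\mathcal F_{t(\rho)}\circ D\Theta|_0$ is injective on $\cK$ for large $\rho$. As $\mathcal F_{t(\rho)}$ vanishes on Lie derivatives of $\Theta(0)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Lemmas \ref{gradient} and \ref{positive} show that the $g_v$ are gradient solitons of positive sectional curvature. We have $R_{g_v}=R_g+O(|v|T^{-1-\delta})$, so the scalar curvature is comparable to $1/T$. If $|\Rm|\le s^{-2}$ on a ball of radius $s$, it follows that $s\le C\sqrt T$ at its center. The geometry is bounded at that scale, so $g_v$ is $\kappa$-noncollapsed. This proves (a).

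Consider the map
\[
\Psi:O(n)\times_G\cK\longrightarrow C^0(S^N,\operatorname{Sym}^2T^*S^N),\qquad [A,v]\longmapsto A\cdot\Theta(v).
\]
It is defined and $C^1$ near the zero section $O(n)/G$. By Lemma \ref{stab}, its restriction to the zero section is an injective immersion, and the tangent vectors to the image at $\Theta(0)$ are Lie derivatives of $\Theta(0)$. By Lemma \ref{transverse} and equivariance, $\Psi$ is an immersion along the zero section. This section is compact, so $\Psi$ is injective on a neighborhood of it. In other words, for small $v,w$ and any $A\in O(n)$,
\begin{equation}\label{slice}
A\cdot\Theta(v)=\Theta(w)\quad\Longrightarrow\quad A\in G\ \text{ and }\ Av=w .
\end{equation}

Now let $\phi$ be a homothety from $g_v$ to $g_w$. Both scalar curvatures have maximum $1$, so $\phi$ is an isometry and $\phi(o_v)=o_w$. The functions $f_v$ and $f_w\circ\phi$ have the same Hessian and vanish to first order at $o_v$, so they agree. Thus $A=\iota_w^{-1}\circ d\phi\circ\iota_v\in O(n)$ satisfies $A\cdot\Theta(v)=\Theta(w)$. By \eqref{slice}, $A\in G$ and $Av=w$.

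Conversely, every $A\in G$ with $Av=w$ is an isometry from $g_v$ to $g_w$, by equivariance. It has the same $1$-jet at $o_v$ as $\phi$, so $\phi=A$. This proves (b) and (c). For the last statement, choose $g$ close to the Bryant soliton in Proposition \ref{sym}, and then shrink the neighborhood of $0$ in $\cK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} and Corollary \ref{corC}]
Let $A\in\cK_1$ be diagonal with distinct entries. If $(Q,q)\in\Sp(k+1)\times\Sp(1)$ fixes $A$, then $Q=\operatorname{diag}(q_1,\dots,q_{k+1})$.

Suppose first that $k=2$. Take $w=(1,1,1)\in\HH^3$, and take $B\in\cK_2$ with $B_{12}=\mathbf i$ and $B_{13}=\mathbf j$. Fixing $w$ forces $q_1=q_2=q_3=q$. Fixing $B$ then forces $q$ to commute with $\mathbf i$ and $\mathbf j$, so $q=\pm1$. Hence $(A,B,w)$ has trivial stabilizer in $G$. By the principal orbit theorem, so does every point of an open dense subset of $\cK$. The quotient of this subset by $G$ is a manifold of dimension $14+14+12-24=16$. Theorem \ref{thmA} now follows from Theorem \ref{thmB}.

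For $k\ge3$, take $B_{1l}=1$ for all $l\ge2$, $B_{23}=\mathbf i$ and $B_{24}=\mathbf j$. Fixing $A$ and $B$ forces $Q=\pm1$. So the generic stabilizer is the factor $\Sp(1)$, which acts trivially on $\cK$. The quotient has dimension $2(2k^2+3k)-(k+1)(2k+3)=(2k+3)(k-1)$.
\end{proof}

\appendix

\section{Curvature of the doubly warped metrics}\label{app}

\begin{proof}[Proof of Lemma \ref{curv}]
We compare with $\HH P^{k+1}$, normalized to have sectional curvature in $[1,4]$. In polar coordinates its metric is \eqref{dwp} with $a=\sin r\cos r$ and $b=\sin r$, so that $t=\cos^2r$. If $J_1,J_2,J_3$ is its quaternionic structure, then
\[
\Rm(A,B,A,B)=|A\wedge B|^2+3\sum_i\langle J_iA,B\rangle^2=\sum_j|w_j|^2+3|w_1+w_2+\omega|^2 .
\]
The second equality fixes the signs of $w_2$ and $\omega$. For these $a$ and $b$, the formulas of the lemma give
\[
K_1=K_2=4,\qquad K_3=K_4=K_5=1,\qquad m_1=m_2=(1-t)/b^2=1 .
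\]
Since $w_1\perp w_2$, the lemma holds for $\HH P^{k+1}$, and hence for its rescalings.

Now take any metric \eqref{dwp} and an orbit on which $t<1$. This orbit is isometric to a distance sphere in a rescaled $\HH P^{k+1}$. We compare the two curvature tensors along it, according to the number of entries equal to $\nu$.

With no entry equal to $\nu$, the Gauss equation gives the intrinsic curvature of the orbit, which is the same for both metrics, minus
\[
\alpha^2|w_2|^2+\alpha\beta|w_4|^2+\beta^2|w_5|^2 .
\]
This is how $\alpha$ and $\beta$ enter $K_2$, $K_4$ and $K_5$.

With one entry equal to $\nu$, we use the Codazzi equation. The second fundamental form is $\beta\,g|_{T\Sigma_r}+(\alpha-\beta)\,g|_\cV$, and the first summand is parallel on $\Sigma_r$. So this part of the curvature is $\beta-\alpha$ times a tensor determined by the intrinsic metric of the orbit. This gives $m_1$.

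With two entries equal to $\nu$, the Riccati equation gives $K_1|w_1|^2+K_3|w_3|^2$.
\end{proof}

\end{document}
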